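\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=3cm, bottom=3cm, left=3.2cm, right=3.2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\newcommand{\bA}{\mathbf A}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\bar{\mathbb Q}_\ell}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
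\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\pD}{{}^p\!D}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[The Ramanujan conjecture from one generic component]{The Ramanujan conjecture over function fields\\ from one generic local component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a global function field, and let $\pi$ be a discrete automorphic representation of $G$. Suppose that one local component $\pi_v$ is generic; both $G$ and $\pi$ may be arbitrarily ramified at $v$. We prove that $\pi$ is cuspidal and is tempered at every unramified place. There is no second local hypothesis and no restriction on the characteristic.

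The main point is that a Whittaker condition at $v$ makes the Hecke functors at the other points of the curve perverse exact. This confines the generic part of the cohomology of Igusa varieties to degrees at most a constant above the middle. A trace identity and Deligne's bound on Frobenius weights then give Casselman's inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Over a global function field $K$, the unitary cuspidal representations of $GL(n)$ are tempered, by the work of Drinfeld and L.~Lafforgue \cite{LLaf}. Other reductive groups have non-tempered cusp forms, and genericity is the condition expected to exclude them. Shahidi \cite{Sh} deduced from conjectures of Arthur and Clozel that a cuspidal representation which is generic at every place is tempered at almost every place. A non-tempered local Arthur packet should have no generic member, so one expects more: genericity at a single place, chosen arbitrarily, should be enough.

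Ciubotaru and Harris \cite{CH1} proved an unconditional theorem in this direction. Let $G$ be simple and $\pi$ cuspidal. They assume that $\pi_v$ is generic \emph{and unramified} at a place where $G$ is not an odd unitary group, that some $\pi_u$ is tempered, and that the characteristic is not too small. They conclude that $\pi$ is tempered at the unramified places. The condition on the characteristic was dropped in \cite{CH2}. OpenAI \cite[Theorem 1.1, Corollary 1.2]{O1} showed that the Satake parameters of cusp forms on split semisimple groups have the shape predicted by Arthur, and so removed the hypothesis at $u$ for split adjoint simple groups. For everywhere unramified forms, Arthur parameters are constructed by Gaitsgory, V.~Lafforgue and Raskin \cite{GLR}. Globally generic representations are treated by Lomel\'i \cite{Lo} for split classical and quasi-split unitary groups, and in \cite{O2} for split adjoint exceptional groups. Sawin and Templier \cite{ST} assume instead a special kind of supercuspidal component, together with cyclic base change.

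In each of these results that assumes genericity, it is available at an unramified place, where it can be read from the Satake parameter. At a ramified place the semisimple local parameter does not detect it: the Steinberg and trivial representations have the same one. Thus even knowledge of the global Arthur parameter does not settle the question. We settle it for all reductive groups and the whole discrete spectrum.

\begin{thm*}[Theorem \ref{main}]
Let $G$ be a connected reductive group over a global function field $K$, and let $\pi$ be a discrete automorphic representation of $G$ with unitary central character. Suppose that $\pi_v$ is generic for one place $v$. Then $\pi$ is cuspidal, and $\pi_w$ is tempered
\begin{enumerate}
\item at every place $w$ where $G$ and $\pi$ are unramified;
\item at every place $w$ where $G$ splits and $\pi_w$ is Iwahori-spherical or generic.
\end{enumerate}
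\end{thm*}

\begin{rmk*}
One expects $\pi_w$ to be tempered at the remaining ramified places too. We do not prove this. If $G$ is semisimple, the conjugates of $\pi$ under $\mathrm{Aut}(\mathbb C)$ satisfy the same hypothesis, so the conclusion holds for every complex embedding of the coefficients.
\end{rmk*}

The proof has three parts. Fix an auxiliary split place $x$ and a dominant cocharacter $\mu$.

The first part is a trace identity. It compares the powers of the Iwahori--Hecke operator of $\mu$ with the powers of Frobenius on an Igusa variety $\Ig_\mu$. The idea of proving such an identity by Lang's theorem in a generalized Picard group, and of then playing Frobenius weights against cohomological degrees, is taken from \cite{O1}. We prove the version we need, for groups that need not be split. We take $\mu$ in general position, as with Flicker's regular functions \cite{Fl}, so no truncation is required.

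The second part is the new one. We show that the part of $H^i_c(\Ig_\mu)$ cut out by a Whittaker condition at $v$ vanishes for $i>\langle 2\rho,\mu\rangle+C$, with $C$ independent of $\mu$. By hard Lefschetz, the failure of the Hecke functors to be perverse exact is governed by one class of degree two. This class can be computed at any point of the curve. We compute it at a point very close to $v$, where Rodier's compact approximation to the Whittaker character produces an oscillatory integral on a cone in the affine Grassmannian. The integral vanishes by the geometric Casselman--Shalika formula. Uniform bounds on degrees also drive \cite{ST}, where they come from supercuspidality. A related exactness theorem, for unramified tempered $D$-modules, is due to F{\ae}rgeman and Raskin \cite{FR}.

The third part is an induction on Levi subgroups, which controls the continuous spectrum. Letting $\mu$ grow then gives Casselman's criterion at $x$. We use no classification of unitary representations, and no theorem of \cite{CH1,CH2,O1}. A local criterion from \cite{O2} is used for the generic case of (2), and nowhere else.

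Section \ref{s:main} deduces the theorem from two propositions on Igusa varieties, which are proved in \S\S\ref{s:local}--\ref{s:igusa}.

\section{Discrete representations and Whittaker characters}\label{s:prelim}

Let $X$ be a smooth projective geometrically connected curve over $\Fq$, with function field $K$ and ad\`ele ring $\bA$. Put $k=\bar{\mathbb F}_q$ and $F=K\otimes k$. The Frobenius automorphism $\tau$ of $k$ acts on $F$ and on its ad\`ele ring $\bA_F$. We fix a prime $\ell\nmid q$, identify $\Ql$ with $\mathbb C$, and omit Tate twists over $k$. Let $\psi$ be a nontrivial character of $\Fq$, and write $\CL_\psi(f)$ for the Artin--Schreier sheaf of a function $f$.

A \emph{discrete representation} is an irreducible space of automorphic forms with unitary central character, square-integrable modulo the center. Suppose that $G$ is quasi-split at $v$, with opposite Borel subgroups $T_vN$ and $B^-$ over $K_v$. Let $t$ be a uniformizer and put $\psi_v(a)=\psi(\Tr\Res a\,dt)$. A Whittaker character is one of the form $\psi_v\circ\lambda_N$, where $\lambda_N:N\to\Ga$ is defined over $K_v$ and is the sum of the simple root coordinates for some pinning over $K_v^{sep}$. To say that $\pi_v$ is \emph{generic} means that $G$ is quasi-split at $v$ and $\pi_v$ has a nonzero Whittaker functional for some such character. We often use Rodier's heredity theorem \cite{Ro1,CS}: if a smooth representation of a Levi subgroup has no Whittaker functionals, neither does its parabolic induction.

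\subsection{Reduction to simply connected groups}
Write the simply connected cover of the derived group as $G_{sc}=\prod_i \Res_{K_i/K}G_i$, with $G_i$ absolutely almost simple.

\begin{lemma}\label{sc}
Let $\pi$ be a discrete representation of $G$. There are discrete representations $\pi_i$ of the $G_i$ with the following properties, for every place $w$. If $\pi_w$ is generic, unramified, or Iwahori-spherical, so are the $\pi_{i,w'}$ for $w'\mid w$. Moreover $\pi_w$ is tempered if and only if all these $\pi_{i,w'}$ are.
\end{lemma}

\begin{proof}
The pullback of $\pi_w$ to $G_{sc}(K_w)$ is a finite direct sum of irreducible representations, conjugate under $G(K_w)$ \cite{Si}. The listed properties pass to each summand, and Casselman's criterion is the same for both groups. The forms in $\pi$ pull back to automorphic forms on $G_{sc}$, not all zero. These are square-integrable by the criterion on exponents \cite[I.4.11]{MW}. Take for $\otimes\pi_i$ an irreducible summand of the space they span.
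\end{proof}

\subsection{Rodier's characters}\label{ss:rodier}
Let $G$ be simply connected and absolutely almost simple, and fix $v$ and $\lambda_N$ as above. Choose a parahoric model $\CG$ of $G$ over $X$, attached at $v$ to a point of the apartment of $T_v$. Choose a closed embedding $\CG_{\CO_v}\subset GL_D$. Let $\lambda$ be a $K_v$-linear form on $D\times D$ matrices which is $d\lambda_N$ on $\mathrm{Lie}\,N$ and zero on $\mathrm{Lie}\,B^-$.

Let $U_v(n)\subset\CG(\CO_v)$ be the $n$-th congruence subgroup. For $n$ a large multiple of $4$, put $m=3n/2$ and
\begin{equation}\label{beta}
\beta(g)=\Tr\Res\big(t^{-m}\lambda(g-1)\,dt\big),\qquad g\in U_v(n).
\end{equation}
Since $2n-m$ is large, this formula defines a homomorphism to $\Ga$ from the vector group over $\Fq$ whose rational points are $U_v(n)/U_v(2n)$. Over $k$ the trace becomes a sum over the points above $v$. Let $e_n$ be the idempotent of the character $\psi\circ\beta$ of $U_v(n)$. Let $e_n'=s_ne_ns_n^{-1}$, where $s_n=(2\rho^\vee)(t^{-m/2})$.

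\begin{lemma}[cf.\ \cite{Ro2}]\label{rodier}
The groups $N_n=s_n(U_v(n)\cap N)s_n^{-1}$ eventually contain any compact subset of $N(K_v)$. If $U_v$ is compact open and $n$ is large, then $e'_ne_{U_v}=e_{N_n}e_{U_v}$, where $e_{N_n}$ is the idempotent of the character $\psi_v\circ\lambda_N$ of $N_n$.
\end{lemma}

\begin{proof}
Conjugation by $s_n$ multiplies a root coordinate of height $j$ by $t^{-mj}$. As $m-n\to\infty$, this gives the first claim. It also shows that $s_n(U_v(n)\cap B^-)s_n^{-1}\subset U_v$ for large $n$. The big cell of $\CG$ gives $U_v(n)=(U_v(n)\cap N)(U_v(n)\cap B^-)$. Up to errors of valuation $2n-O(1)$, the function $\lambda(g-1)$ equals $\lambda_N(g)$ on the first factor and $0$ on the second. These errors do not affect \eqref{beta}, and $t^{-m}\lambda_N(g)=\lambda_N(s_ngs_n^{-1})$.
\end{proof}

\section{The main theorems}\label{s:main}

\begin{thm}\label{main}
Let $G$ be connected reductive over $K$, and let $\pi$ be a discrete representation with one generic local component $\pi_v$. Then $\pi$ is cuspidal. The component $\pi_w$ is tempered if $G$ and $\pi$ are unramified at $w$. It is also tempered if $G$ splits at $w$ and $\pi_w$ is Iwahori-spherical or generic.
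\end{thm}

We first state the geometric input, in the setting of \S\ref{ss:rodier}. Let $x\ne v$ be a place where $G$ splits, with uniformizer $\varpi_x$ and residue field $k_x$ of order $q_x$. Fix $\bar x\in X(k)$ above $x$. Choose a split maximal torus $T$ and a Borel subgroup over $K_x$. Let $I$ be the corresponding Iwahori subgroup, of volume one, and arrange that $\CG(\CO_x)=I$. For dominant $\mu\in X_*(T)$ put
\[
a_\mu=\mu(\varpi_x),\qquad d(\mu)=\langle2\rho,\mu\rangle .
\]
Let $W$ be the Weyl group and $W'$ the automorphism group of the root system. For a standard parabolic subgroup $P$, let $2\rho_P$ be the sum of the roots in its unipotent radical.

\begin{defn}
A cocharacter $\mu$ is \emph{general} if it is strictly dominant, lies in $|W'|X_*(T)$, and satisfies $\langle2\rho_P,w\mu\rangle\neq0$ for all $P\ne G$ and all $w\in W$.
\end{defn}

For an effective divisor $\Sigma$ prime to $x$, let $\CB_\Sigma$ be the stack of $\CG$-torsors on $X$ trivialized along $\Sigma$. Let $\Ig_{\mu,\Sigma}$ be the stack over $k_x$ of pairs $(E,\phi)$, where $E\in\CB_\Sigma$ and $\phi:{}^\tau\!E\dashrightarrow E$ is an isomorphism away from $\bar x$, respecting the trivializations, of relative position exactly $a_\mu$ at $\bar x$. This is a stratum in a stack of shtukas. As $\Sigma$ grows we obtain a finite \'etale tower on which $G(\bA^x)$ acts \cite{ArH}. Put
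\[
H^i(\mu)=\varinjlim_\Sigma H^i_c(\Ig_{\mu,\Sigma}\otimes k,\Ql).
\]

Fix a compact open subgroup $U=U_v\,I\,U^{v,x}$, with $U^{v,x}$ a principal congruence subgroup, and put $X_U=G(K)\backslash G(\bA)/U$. Fix a Siegel set covering $X_U$ \cite{Ha1}. Let $\Omega_r\subset X_U$ be the image of the part on which every simple root has logarithmic height at most $r$. Then $|\Omega_r|$ grows at most polynomially in $r$.

\begin{prop}\label{trace}
Let $\mu$ be general. Then each $\Ig_{\mu,\Sigma}$ is of finite type. Let $h=h_v\otimes e_{U^{v,x}}$, with $h_v$ in the Hecke algebra of $U_v$, and put $f_j=h\otimes 1_{Ia_\mu^jI}$. There is a constant $c$ such that, for all large $j$, the function $\sum_{\gamma\in G(K)}f_j(g^{-1}\gamma g)$ on $X_U$ is supported in $\Omega_{cj}$, and
\begin{equation}\label{eq:trace}
\int_{G(K)\backslash G(\bA)}\sum_{\gamma\in G(K)}f_j(g^{-1}\gamma g)\,dg=\sum_i(-1)^i\Tr\big(\Frob_x^j\,h\mid H^i(\mu)\big).
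\end{equation}
\end{prop}

\begin{prop}\label{vanish}
Fix $U^{v,x}$ and a sufficiently large $n$. There is a constant $C$ such that, for every general $\mu$,
\[
e_nH^i(\mu)^{U^{v,x}}=0\qquad\text{for } i>d(\mu)+C .
\]
\end{prop}

These are proved in \S\ref{s:igusa}. They imply the essential case of the theorem.

\begin{prop}\label{iwahori}
Let $G$ be connected reductive and $\pi$ discrete, with $\pi_v$ generic. If $G$ splits at $x\neq v$ and $\pi_x$ is Iwahori-spherical, then $\pi_x$ is tempered.
\end{prop}

\begin{proof}
We use induction on the absolute semisimple rank, for all $K$ at once. The case of a torus is trivial. By Lemma \ref{sc} we may assume $G$ simply connected and absolutely almost simple. Choose $\lambda_N$ so that $\pi_v$ has a Whittaker functional. Choose $U$ so that $\pi^U\ne0$ and this functional is nonzero on $\pi_v^{U_v}$.

\emph{The test function.} By the spectral decomposition \cite{MW}, $L^2(X_U)=\CH_d\oplus\CH_c$, where the discrete part $\CH_d$ is finite-dimensional. The space $\CH_c$ is a direct integral over finitely many families $\Ind_P^G(\omega\otimes\chi)^U$. Here $\omega$ is a discrete representation of a proper Levi subgroup and $\chi$ runs over unitary unramified characters. Put
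\[
h_v=e_{U_v}e'_ne_{U_v}=(e_n'e_{U_v})^*(e'_ne_{U_v}).
\]
This is a positive semidefinite operator. By Lemma \ref{rodier} it is nonzero on $\pi_v$ for large $n$, since $e_{N_n}$ preserves the Whittaker functional.

Suppose $\omega_v$ is not generic. The induction of its universal unramified twist has zero twisted Jacquet module, by heredity. The $U_v$-invariants of this induction are finitely generated over the ring of functions on the torus of twists. They are therefore killed by $e_{N_n}$ for large $n$. Fix $n$ so large that $h$ kills all such families and Proposition \ref{vanish} applies. In the other families $\omega_v$ is generic and $\omega_x$ is Iwahori-spherical, so $\omega_x$ is tempered by induction.

\emph{The spectral side.} Let $\mu$ be general and put $\theta=q_x^{-d(\mu)/2}1_{Ia_\mu I}$. Then $h\theta^j=q_x^{-jd(\mu)/2}f_j$. Let $(\epsilon_z)_{z\in X_U}$ be the orthonormal basis of normalized characteristic functions. For large $j$, the left side of \eqref{eq:trace}, multiplied by $q_x^{-jd(\mu)/2}$, is
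\[
t_j=\sum_{z\in\Omega_{cj}}\langle h\theta^j\epsilon_z,\epsilon_z\rangle .
\]
On tempered representations the norm of $\theta^j$ is bounded by a fixed polynomial in $j$, by the estimate for Harish-Chandra's function $\Xi$. Hence the contribution of $\CH_c$ to $t_j$ grows at most polynomially.

Let $R$ be the spectral radius of $\theta$ on $h\CH_d$, and suppose $R>1$. The exponents of square-integrable forms are strictly negative, so their $L^2$-mass outside $\Omega_r$ decays exponentially in $r$ \cite[I.4.1, I.4.11]{MW}. The norm of $h\theta^j$ on $\CH_d$ is at most $R^j$ times a polynomial. It follows that
\[
t_j=\Tr(h\theta^j\mid\CH_d)+o(R^j)=\sum_\zeta c_\zeta\zeta^j+o(R^j).
\]
Here $\zeta$ runs over the eigenvalues of $\theta$ on $h\CH_d$, and $c_\zeta$ is the trace of $h$ on the generalized eigenspace. Each $c_\zeta$ is positive. Thus $\limsup|t_j|^{1/j}=R$.

\emph{The geometric side.} The operator $h$ factors through a conjugate of $e_n$. By Proposition \ref{vanish} it kills $H^i(\mu)$ for $i>d(\mu)+C$. The eigenvalues of $\Frob_x$ on $H^i(\mu)$ have absolute value at most $q_x^{i/2}$ \cite[3.3.4]{De}. So \eqref{eq:trace} gives $\limsup|t_j|^{1/j}\le q_x^{C/2}$. Taking $C\ge0$, we have $R\le q_x^{C/2}$ in all cases.

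The eigenvalues of $\theta$ on $\pi_x^I$ occur in $h\CH_d$. They are the numbers $\chi(a_\mu)$, for $\chi$ an exponent of the normalized Jacquet module of $\pi_x$. Replacing $\mu$ by its multiples, with $C$ fixed, gives $|\chi(a_\mu)|\le1$. General cocharacters span a dense set of rays in the dominant chamber, so this holds for all dominant $\mu$. This is Casselman's criterion for temperedness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $\pi$ is not cuspidal. Then it is a subquotient of $\Ind_P^G(\omega\otimes\chi)$, where $\omega$ is a unitary cuspidal representation of a proper Levi subgroup and $\chi$ is a positive real character. Square-integrability forces $\chi\neq1$ \cite[I.4.11]{MW}. By heredity $\omega_v$ is generic. Choose $x\ne v$ where $G$ splits and $\pi,\omega$ are unramified. Both $\pi_x$ and $\omega_x$ are tempered by Proposition \ref{iwahori}. Comparing their Satake parameters gives $\chi=1$, a contradiction.

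For the other assertions we may assume $G$ simply connected and absolutely almost simple, by Lemma \ref{sc}. Let $\sigma$ be a semisimple global parameter attached to $\pi$ by V.~Lafforgue \cite{VLaf}. At each place $w$, its semisimplified restriction is the local parameter of $\pi_w$ \cite{GL}. At an unramified place this is the Satake parameter. Compose $\sigma$ with a faithful representation of the finite form of ${}^LG$. Each irreducible summand is pure of some real weight \cite[VII.6]{LLaf}. Proposition \ref{iwahori}, at one split unramified place, shows that these weights are zero. Hence all unramified components are tempered.

Now let $G$ split at $w$ and let $\pi_w$ be generic. By \cite[1.8.4]{De}, the Weil--Deligne representation of $\mathrm{Ad}\circ\sigma$ at $w$ is pure of weight zero. We use the following criterion \cite[\S5]{O2}: a generic irreducible representation of a split adjoint simple group over a local function field is tempered if its semisimple parameter extends to a Weil--Deligne parameter whose adjoint is pure of weight zero. Choose an irreducible representation of $G_{ad}(K_w)$ whose pullback contains $\pi_w$. It is generic, and its parameter lifts that of $\pi_w$ \cite{GL}. So it is tempered, and hence so is $\pi_w$. The Iwahori-spherical case is Proposition \ref{iwahori} if $w\ne v$, and has just been treated if $w=v$.
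\end{proof}

\begin{cor}
A discrete representation that is generic at one place is generic at every unramified place. A residual representation has no generic local component. Neither does a cuspidal representation with a non-tempered unramified component.
\end{cor}

\begin{proof}
A tempered unramified representation is the summand of a unitary principal series generated by the spherical vector. The Whittaker functional is nonzero on that vector by \cite{CS}. Now apply Theorem \ref{main}.
\end{proof}

\section{An oscillatory integral on the affine Grassmannian}\label{s:local}

From now on we are in the setting of \S\ref{ss:rodier}. Let $G_0$ be the pinned split form of $G$ over $k$, with subgroups $T_0,N_0,B_0^-=T_0N_0^-$ and Lie algebras $\fg\supset\fn$. Let $\lambda_0\in\fg^*$ be the sum of the simple root coordinates. Let $\Gr=G_0(k((s)))/G_0(k[[s]])$. Write $\IC_V$ for the Satake sheaf of a representation $V$ of the dual group $G^\vee$. Put $\delta=\IC_1$ and $\CA=\IC_{\fg^\vee}$.

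\subsection{The vanishing}
The open cell of $\Gr$ is $\ker\big(G_0(k[s^{-1}])\to G_0(k)\big)$. Let $Q$ be its intersection with the support of $\CA$. Loop rotation makes $Q$ an affine cone with vertex $1$. The coefficient of $s^{-1}$ is a $G_0$-equivariant map $p:Q\to\fg$, homogeneous of degree one. (For this map see Achar and Henderson \cite{AcH}.) Let $\varpi$ be a coordinate on $\mathbb A^1$. Let $R$ be the completed local ring of $Q\times\mathbb A^1$ at $(1,0)$, and put $Z=\operatorname{Spec}R[1/\varpi]$.

\begin{lemma}\label{cone}
For every $a\ge1$ and every nontrivial $\psi$, we have
\[
R\Gamma\big(Z,\CA\otimes\CL_\psi(\varpi^{-a}\lambda_0p)\big)=0 .
\]
\end{lemma}

\begin{proof}
Completion does not change this cohomology \cite{Fu1}. So it is the stalk at $(1,0)$ of the direct image of the same sheaf from $Q\times\Gm$ to $Q\times\mathbb A^1$. That direct image is equivariant for a contracting action of $\Gm$, so its stalk is its global cohomology. After rotating $Q$ by $\varpi^a$, we are reduced to showing
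\begin{equation}\label{eq:cone}
R\Gamma\big(Q,\CA\otimes\CL_\psi(\lambda_0p)\big)=0 .
\end{equation}

\emph{Step 1: restriction to $\fn$.} If $p^{-1}(0)$ had positive dimension, it would contain a one-dimensional orbit of $T_0\times\Gm$, by Borel's fixed point theorem. Such an orbit is an affine root curve $z\mapsto x_\alpha(zs^{-j})$, and here $j\geq2$. Its closure joins $1$ to the point of $\Gr$ given by $\pm j\alpha^\vee$, which is not a weight of $\fg^\vee$. Hence $p^{-1}(0)=\{1\}$, and $p$ is finite. Consequently $p^{-1}(\fn)$ is the set of points that $2\rho^\vee$ contracts to $1$. This is the intersection of the support of $\CA$ with the orbit $N_0(k((s)))\cdot1$. On it, $\lambda_0p$ is the standard Whittaker function. The geometric Casselman--Shalika formula \cite{NP} says that the compactly supported cohomology of this orbit, with coefficients in $\IC_V$ twisted by that function, is zero for every nontrivial irreducible $V$. Thus
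\begin{equation}\label{eq:CS}
R\Gamma_c\big(\fn,p_*\CA\otimes\CL_\psi(\lambda_0)\big)=0 .
\end{equation}

\emph{Step 2: an open orbit.} Grade $\fg=\bigoplus\fg_j$ by height. Put $V^+=\bigoplus_{j\ge1}\fg_j^*$ and $V^-=\bigoplus_{j\le1}\fg_j^*$. Let $V^\circ\subset V^+$ be the open set where all simple root coordinates are nonzero. Both $V^+$ and $V^\circ$ are $B_0^-$-stable. We claim that $V^\circ$ is a single orbit.

A Weyl group element that moves a point of $V^\circ$ into $V^+$ keeps all simple roots positive, so it is trivial. By the Bruhat decomposition, points of $V^\circ$ conjugate under $G_0$ are therefore conjugate under $B^-_0$. There are finitely many nilpotent coadjoint orbits in every characteristic \cite{KW,Xu}. So $B_0^-$ has finitely many orbits on $V^\circ$, and $N_0^-$ has finitely many on the affine space $\lambda_0+\bigoplus_{j\ge2}\fg_j^*$. Orbits of a unipotent group on an affine variety are closed, so there is only one. This proves the claim.

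\emph{Step 3: hyperbolic localization.} Let $\mathcal P$ be the Fourier transform of $p_*\CA$. It is equivariant for $G_0$ and for scaling, hence for the action of $\Gm$ with weight $2j-2$ on $\fg_j^*$. This action has fixed locus $\fg_1^*$, attractor $V^+$ and repeller $V^-$. Let $\mathcal P^+$ be the $!$-restriction of $\mathcal P$ to $V^+$. Braden's theorem \cite{Br} identifies the stalk of $\mathcal P^+$ at $\lambda_0$ with $R\Gamma_c(\lambda_0+\fn^\perp,\mathcal P)$. Up to shift this is \eqref{eq:CS}, so it is zero. By Step 2, $\mathcal P^+$ vanishes on the open set $V^\circ$. Therefore the costalk of $\mathcal P$ at $\lambda_0$ vanishes. The Fourier transforms defined with and without supports agree \cite{KL}, so this costalk is a shift of the left side of \eqref{eq:cone}.
\end{proof}

\subsection{Modifications close to $v$}
Fix a point $\bar v$ above $v$, with completed local ring $k[[t]]$. Let $L=k((\varpi))$ be a sufficiently large finite separable extension of $k((t))$. Write $y\in\CO_L$ for the image of $t$, and regard it as a point of $X$ close to $\bar v$. Let $\Gr_\CG$ be the affine Grassmannian of $\CG$ along $t=y$, an ind-scheme of ind-finite type over $\CO_L$. Put $s=t-y$. Choose an isomorphism $\CG\cong G_0$ over $L[[s]]$ that carries $\lambda$ to $\lambda_0$ at $s=0$. It identifies the generic fiber of $\Gr_\CG$ with $\Gr_L$. By the \emph{vertex section} of $\operatorname{Spec}R$ we mean $\{1\}\times\operatorname{Spec}\CO_L$.

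\begin{lemma}\label{loop}
For all large $n$ there are $a\ge1$ and $u\in\CG(R[[t]][1/s])$ such that:
\begin{enumerate}
\item $u=1$ on the vertex section;
\item the map $Z\to\Gr_L$ defined by $u$ is the projection to $Q_L$, followed by rotation by an element of $L^\times$;
\item the expansion of $u$ in $R[1/\varpi][[t]]$ is congruent to $1$ modulo $t^n$, and
$\beta(u)\equiv-\varpi^{-a}\lambda_0p$ modulo $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an affine neighborhood of the unit section in the closure of $Q_L$ in $\Gr_\CG$, with coordinates vanishing on that section. Near the vertex of $Q_L$ each coordinate has the form $f/(1+f')$, where $f,f'\in L[Q]$ have no constant term. After rotation by a large power $y^e$, these have coefficients in $\CO_L$. We obtain a map $\operatorname{Spec}R\to\Gr_\CG$. As $R$ is strictly henselian and $\CG$ is smooth, it lifts to a loop $u_0$, which we normalize to be $1$ on the vertex section. Write
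\[
u_0=1+s^{-b}\sum_{j\ge1}X_j ,
\]
where $X_j$ is a matrix over $\CO_L[[t]]\otimes k[Q]_j$. Enlarge $b$ so that $t^b\lambda$ is integral. By construction, the polar part of $s^{-b}X_1$ at $s=0$ is $y^ep/s$. Note that $b$ and $e$ do not depend on $n$.

Let $n$ be large. Choose $c\in y^{n+b}\CO_L^\times$ with $cy^{e-m}=\varpi^{-a}$. Then $a\geq1$, because $m>n+b+e$. Rotation by $c$ gives
\[
u_1=1+s^{-b}\sum_{j\ge1} c^jX_j .
\]
Put $\Lambda=R[[t/y]]\subset R[1/\varpi][[t]]$. The entries of $u_1-1$ lie in $y^n\Lambda$, and the terms with $j\ge2$ lie in $y^{2n}\Lambda$. In particular, $u_1$ modulo $t^n$ is a point of $\CG(R[t]/t^n)$. Lift its inverse to $\kappa\in\CG(R[[t]])$, equal to $1$ on the vertex section. The entries of $\kappa-1$ lie in $y^n\Lambda$, since $t^n$ does. Put $u=u_1\kappa$. Everything is now clear except the value of $\beta(u)$.

The functional $\Res_{t=0}\,t^{-m}\lambda(\cdot)\,dt$ takes values in $R$ on matrices over $R[[t]]$. It also does so on matrices over $y^{2n}\Lambda$, because $2n\ge m+b$. Expanding
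\[
u-1=(u_1-1)+(\kappa-1)+(u_1-1)(\kappa-1),
\]
we find
\[
\beta(u)\equiv c\Res_{t=0}\,t^{-m}s^{-b}\lambda(X_1)\,dt \pmod R .
\]
By Weierstrass division, the sum of the residues of this form at $t=0$ and $t=y$ lies in $R$. The residue at $t=y$ is $y^{e-m}\lambda_0p$. This proves (3).
\end{proof}

\section{Hecke functors on Whittaker sheaves}\label{s:hecke}

We work over $k$ and fix $n$ as in Lemma \ref{loop}. Let $\Sigma$ have multiplicity $n$ at $v$, and put $\CB=\CB_\Sigma$. Pushing out the torsor $\CB_{\Sigma+nv}\to\CB$ along $\beta$ gives a $\Ga$-torsor $\CB^\natural\to\CB$. A \emph{Whittaker sheaf} is a $(\Ga,\CL_\psi)$-equivariant complex on $\CB^\natural$ that comes from a mixed complex over a finite field. Its perverse constituents are again Whittaker sheaves. Everything below applies equally to $\psi^{-1}$. We use the decomposition and relative hard Lefschetz theorems \cite{BBD,Su} on quasi-compact open substacks. This suffices because Hecke correspondences are of finite type.

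\subsection{Spherical functors}
Let $V$ be irreducible. The stalk of $\IC_V$ at $1$ lies in even degrees. Its dimension in degree $-2i$ is the multiplicity of $V$ in the functions of degree $i$ on the nilpotent cone of $\fg^\vee$ \cite{Lu}. Also $H^2(BG_0)=0$. Hence, in the equivariant derived category, $\Hom(\IC_V,\delta[2])=0$ unless $V=\fg^\vee$. In that case it is spanned by one map
\[
\xi:\CA\to\delta[2].
\]
By rigidity of the Satake category, for any $V$,
\begin{equation}\label{factor}
\text{every map }\IC_V\to\IC_V[2]\text{ is a sum of composites }\IC_V\to\IC_V*\CA\xrightarrow{1*\xi}\IC_V[2].
\end{equation}

Remove from $X_k$ the points above $\Sigma$ and $x$, and those where $\CG$ is not reductive. Let $\tilde X$ be a connected finite \'etale cover of the remainder which splits the Galois action on the Dynkin diagram, chosen minimal. The sheaves $\IC_V$ and the map $\xi$ spread out over $\tilde X$. We may assume that $y$ lifts to $\tilde X(L)$. Consider the Hecke stack of modifications $E\dashrightarrow E'$ at a point of $\tilde X$. Let $p_1$ be its map to $\CB^\natural$ given by $E$, and $p_2$ its map to $\CB^\natural\times\tilde X$ given by $E'$ and the point. Put
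\[
T_V\CF=p_{2*}(p_1^*\CF\otimes\IC_V).
\]
On the support of $\IC_V$ the map $p_2$ is projective. The complex $T_V\CF$ is universally locally acyclic over $\tilde X$. If $\CF$ is pure, then $T_V\CF$ is the direct sum of its shifted perverse cohomology sheaves. These are then locally acyclic too, so their restrictions to fibers are perverse up to the usual shift.

\begin{prop}\label{exact}
If $\CF$ is a perverse Whittaker sheaf, then $T_V\CF[1]$ is perverse for every $V$.
\end{prop}

\begin{proof}
We may assume $\CF$ simple. We first show that
\[
\xi_\CF:T_{\fg^\vee}\CF[-2]\to\CF\boxtimes\Ql
\]
is zero on perverse cohomology.

Suppose not. The target is a shifted simple perverse sheaf and the source is semisimple. So $\xi_\CF$ has a section over $\mathcal U\times\tilde X$, where $\mathcal U\subset\CB^\natural$ is a quasi-compact $\Ga$-stable open substack containing a $k$-point $E$ with $\CF_E\ne0$. By adjunction the section gives a map $p_2^*\CF\to p_1^*\CF\otimes\CA[-2]$. Restrict it to the modifications of $E$ at the $L$-point $y$. Over the preimage of $\mathcal U$ we get
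\begin{equation}\label{section}
p_2^*\CF\longrightarrow\CF_E\otimes\CA[-2].
\end{equation}
At the trivial modification, the composite of \eqref{section} with $\xi$ is the identity of $\CF_E$.

Trivialize $E$ on the formal discs above $v$, compatibly with its level structure. Regluing by the loop $u$ of Lemma \ref{loop} gives a $\CG$-torsor $E'$ on $X\times\operatorname{Spec}R$. It comes with a trivialization over $R[[t]]$. Use this as its level structure at $\bar v$, and keep the level structure of $E$ at the other points. This defines
\[
p':\operatorname{Spec}R\to\CB^\natural .
\]
The map $p'$ is constant with value $E$ on the vertex section, so it lands in $\mathcal U$.

Over $Z$ the point $y$ is disjoint from $\bar v$, and $p_2$ gives $E'$ the level structure transported from $E$. The two level structures differ by $u$ modulo $t^{2n}$. Thus $p_2|_Z$ is the translate of $p'|_Z$ by $\pm\beta(u)\in\Ga(Z)$. Translate $p'$ by the element of $R$ in Lemma \ref{loop}(3), which vanishes on the vertex section. Equivariance of $\CF$ then gives
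\[
p'^*\CF|_Z\cong p_2^*\CF|_Z\otimes\CL_\psi(\pm\varpi^{-a}\lambda_0p).
\]
Now $R\Gamma(\operatorname{Spec}R,p'^*\CF)=\CF_E$. By \eqref{section} and Lemma \ref{loop}(2), we obtain maps
\[
\CF_E\to R\Gamma(Z,p'^*\CF)\to\CF_E\otimes R\Gamma\big(Z,\CA\otimes\CL_\psi(\pm\varpi^{-a}\lambda_0p)\big)[-2]\to\CF_E .
\]
The last one is restriction to the geometric generic point of the vertex section, followed by $\xi$. The composite is the identity, while the third term is zero by Lemma \ref{cone}. This contradiction proves the claim.

Fix a closed point $z\in\tilde X$, and write $\CF*\IC_V$ for the Hecke functor at $z$. By local acyclicity, the claim holds for the functor at $z$. It then holds for every direct sum of shifted simple Whittaker sheaves, and in particular for $\CF*\IC_V$. The Chern class of an equivariant ample line bundle on $\Gr$ defines a map $\IC_V\to\IC_V[2]$, which induces the relative Lefschetz operator on $\CF*\IC_V$. By \eqref{factor}, that operator is zero on perverse cohomology. Relative hard Lefschetz now shows that $\CF*\IC_V$ is perverse. As $z$ was arbitrary, $T_V\CF[1]$ is perverse.
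\end{proof}

\subsection{Iwahori translations}
The category $D_I$ of Iwahori-equivariant complexes on the affine flag variety acts on sheaves on $\CB^\natural$ by convolution at $\bar x$. Let $Z_V\in D_I$ be Gaitsgory's central sheaf \cite{Ga}, the nearby cycles of $\IC_V$. Let $J_\nu$ be the Wakimoto sheaves. For dominant $\mu$, one of $J_{\pm\mu}$ is the extension by zero of $\Ql[d(\mu)]$ from the cell of $a_\mu^{\pm1}$. Arkhipov and Bezrukavnikov \cite[\S3]{AB} construct a triangulated functor on equivariant coherent sheaves on the Springer resolution. Composing with pullback from the flag variety gives a triangulated functor
\begin{equation}\label{AB}
D^b\mathrm{Coh}^{G^\vee}(G^\vee/B^\vee)\to D_I,\qquad V\otimes\CO(\nu)\mapsto Z_V*J_\nu .
\end{equation}

\begin{cor}\label{amplitude}
There is a constant $C_1$ such that $\CF*J_\nu\in\pD^{\le C_1}$ for every $\nu\in X_*(T)$ and every Whittaker sheaf $\CF\in\pD^{\le0}$.
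\end{cor}

\begin{proof}
The Hecke correspondences for $\CG$ remain proper at $\bar x$. So $\CF*Z_V$ is the complex of nearby cycles of $T_V\CF$ at $\bar x$. By Proposition \ref{exact} and the exactness of nearby cycles, $\CF*Z_V\in\pD^{\le0}$ for all $V$.

Let $r=\dim G^\vee/B^\vee$. Resolve the structure sheaf of the diagonal in $(G^\vee/B^\vee)^2$ equivariantly by bundles $V_i\otimes\CO(\nu_i)\boxtimes\CO(\nu_i)$, $i\ge0$, and keep the terms with $i\le2r$. Equivariant Ext groups vanish above degree $2r$, so the diagonal is a direct summand of this finite complex. Hence every $\CO(\nu)$ is a direct summand of an iterated extension of the objects
\[
H^j\big(\CO(\nu+\nu_i)\big)\otimes V_i\otimes\CO(\nu_i)[i-j],\qquad 0\le i\le2r,\quad 0\le j\le r .
\]
Apply \eqref{AB}. Then $\CF*J_\nu$ is a direct summand of an iterated extension of complexes $\CF*Z_V*J_{\nu_i}[i-j]$. Only finitely many $\nu_i$ occur, and convolution with each $J_{\nu_i}$ has finite amplitude.
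\end{proof}

\section{Igusa varieties}\label{s:igusa}

By the theorems of Tsen, Steinberg and Borel--Springer, $G_F$ is quasi-split and $H^1(F,G)$ is trivial. Put $\CX=G(F)\backslash G(\bA_F)$. Then $\CB_\Sigma(k)$ is the quotient groupoid of $\CX$ by the level subgroup $\bar U_\Sigma\subset G(\bA_F)$.

\subsection{Reduction theory over $k$}
We need Harder's reduction theory \cite{Ha1} with constant field $k$, and we recall the argument. Fix $\Sigma$ and a Borel subgroup $T_1N_1$ of $G_F$. Choose a product $\mathbf K$ of special parahoric subgroups adapted to $T_1$, agreeing with $\CG$ almost everywhere. Write $g\in G(\bA_F)$ as $n_1t_1\kappa$ by the Iwasawa decomposition, and let $H(g)$ be the degree of $t_1$. It lies in a lattice. The Borel subgroup filters the adjoint bundle of the torsor $E_g$, with graded pieces indexed by the relative roots $\alpha$ and by $0$. We normalize $H$ so that all Harder--Narasimhan slopes of the piece $\alpha$ are within a fixed constant of $\langle\alpha,H(g)\rangle$.

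\begin{lemma}\label{reduction}
There are constants $c_0$ and $C_2$ with the following properties.
\begin{enumerate}
\item Every point of $\CB_\Sigma(k)$ has a representative $g$ with $\langle\alpha,H(g)\rangle\ge-c_0$ for all simple $\alpha$.
\item The points having such a representative with a given value of $H$ lie in the image of a $k$-scheme of finite type and dimension at most $C_2$.
\item If $S\subset\CB_\Sigma$ is a locally closed substack of finite type whose automorphism groups have dimension $a$, then $\dim S+a\le C_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Degrees of subbundles of $\ad E_g$ are bounded above, so we may choose $g$ in its coset to maximize $\langle2\rho,H(g)\rangle$. Rational points of the Levi subgroup attached to a simple root $\alpha$ change $H$ by multiples of $\alpha^\vee$. This reduces (1) to relative rank one, that is, to groups of type $SL_2$ and $SU_3$ over a fixed curve. For $SL_2$, Riemann--Roch gives a line subbundle of any rank two bundle whose slope is at least the slope of the bundle minus a constant. For $SU_3$ we need an isotropic line with this property. Allowing poles along a divisor of degree $b$ gives $6b+O(1)$ independent sections, after normalizing the degree. Isotropy imposes $2b+O(1)$ homogeneous quadratic equations over $k$. These have a nonzero solution for some bounded $b$.

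(2) Let $\mathbf K'\subset\bar U_\Sigma$ be a principal congruence subgroup of $\mathbf K$. The element $\kappa$ matters only modulo $\mathbf K'$. The class of $t_1$ lies in a translate of a fixed finite type moduli space of $T_1$-bundles with level structure. The element $n_1$ matters only in
\[
N_1(F)\backslash N_1(\bA_F)/\big(N_1(\bA_F)\cap t_1\mathbf K't_1^{-1}\big).
\]
Filter $N_1$ by height. Each step contributes $H^1$ of a vector bundle of fixed rank whose slopes are bounded below, by (1). These spaces have bounded dimension.

(3) Only finitely many values of $H$ occur on $S$, since the slopes of $\ad E$ are bounded there. So $S$ is covered by a scheme of dimension at most $C_2$. The fibers of this cover have dimension at least $a$.
\end{proof}

\subsection{The trace identity}

\begin{proof}[Proof of Proposition \ref{trace}]
\emph{Step 1: the points.} Let $b_\mu\in G(\bA_F)$ be $a_\mu$ at $\bar x$ and $1$ at all other points. Let $\bar I$ be the product of the Iwahori subgroups at the points above $x$. Since $\mu$ is strictly dominant, successive approximation in the Iwahori decomposition gives two standard facts (\cite[Theorem 2.1.2]{GHKR} with Lang's theorem, and \cite{Fl}):
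\begin{itemize}
\item $\bar I$ acts transitively on $\bar Ib_\mu\bar I$ by $\tau$-conjugation, and the stabilizer of $b_\mu$ is $T(\CO_x)$;
\item conjugation gives a bijection $I/T(\CO_x)\times a_\mu^jT(\CO_x)\to Ia_\mu^jI$.
\end{itemize}
For $b\in\{1,b_\mu\}$ put $\CX^b=\{z\in\CX:\tau z=zb\}$. Let $U'=U^x_\Sigma\, T(\CO_x)$, where $U_\Sigma^x\subset G(\bA^x)$ is the congruence subgroup of level $\Sigma$. The first fact, and Lang's theorem away from $x$, identify $\Ig_{\mu,\Sigma}(k)$ with the groupoid $\CX^{b_\mu}/U'$. The Frobenius over $k_x$ acts as $\tau^{\deg x}$, which is right translation by $a_\mu$. In the same way $\CX^1/U_\Sigma^xI=\CB_\Sigma(\Fq)$. This is $G(K)\backslash G(\bA)/U_\Sigma^xI$, because $H^1(K,G)$ is trivial \cite{Ha2}.

\emph{Step 2: finiteness.} Let $(E,\phi)\in\Ig_{\mu,\Sigma}(k)$, with a representative as in Lemma \ref{reduction}(1). Suppose that some $\langle\alpha,H\rangle$ is very large compared with $\mu$. Order the simple roots by the size of $\langle\alpha,H\rangle$ and cut at a large enough ratio. We obtain a proper parabolic subgroup $P$ whose nilradical gives a subbundle $\fu\subset\ad E$ with this property: the least slope of $\fu$ exceeds the greatest slope of $\ad E/\fu$ by more than the order of the pole of $\ad\phi$. Hence $\phi$ maps ${}^\tau\fu$ generically onto $\fu$.

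These two bundles have the same degree, and $\phi$ is an isomorphism away from $\bar x$. So $\det(\phi|\fu)$ has order zero at $\bar x$. On the other hand, $\fu$ gives a sub-isocrystal of the adjoint isocrystal of $b_\mu$ at $x$. It is therefore stable under the Newton cocharacter $\mu$, which thus lies in $P$. The order of the determinant is the sum of the weights of $\mu$ on $\fu$. This has the form $\langle2\rho_P,w\mu\rangle\neq0$, a contradiction. So $H$ is bounded. By Lemma \ref{reduction}(2), $\Ig_{\mu,\Sigma}$ is of finite type.

Now let $g$ be in the Siegel set of $G(\bA)$, and suppose $f_j(g^{-1}\gamma g)\ne0$. Then $\gamma$ is a rational automorphism of $E_g$ with poles of order $O(j)$. If some simple root has height greater than $cj$ at $g$, with $c$ large, the same comparison of slopes puts $\gamma$ in a proper parabolic $K$-subgroup. The product formula for its determinant on the nilradical reads
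\[
j\deg(x)\langle2\rho_P,w\mu\rangle+O(1)=0,
\]
where the bounded term comes from $v$. This is impossible for large $j$, which proves the assertion on supports.

\emph{Step 3: the two counts.} Take $\Sigma$ so large that $U^x_\Sigma\subset U_vU^{v,x}$ and $\Ig_{\mu,\Sigma}$ is a quasi-projective scheme. Give $U_\Sigma^x$ volume one; both sides of \eqref{eq:trace} depend in the same way on this choice. Put
\[
\mathcal Y=\{(z,u):z\in\CX,\ u\in\operatorname{supp}(h)\times a_\mu^jT(\CO_x),\ zu=z\},
\]
and let $\mathcal Y^b$ be the subset where $z\in\CX^b$. The group $U'$ acts by translation on $z$ and by conjugation on $u$. By Step 1, the left side of \eqref{eq:trace} is the cardinality of the groupoid $\mathcal Y^1/U'$, weighted by $h(u^x)$. By Fujiwara's theorem \cite{Fu2} for the finite \'etale Hecke correspondences, the right side is the same weighted cardinality of $\mathcal Y^{b_\mu}/U'$, once $j$ is large. It suffices to find a $U'$-equivariant bijection $\mathcal Y^1\to\mathcal Y^{b_\mu}$ that preserves $u$.

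\emph{Step 4: the bijection.} For $(z,u)\in\mathcal Y$ with $z=G(F)g$, the element $\gamma=gug^{-1}\in G(F)$ is well defined up to conjugacy. Fix a class that occurs in $\mathcal Y^1$ or $\mathcal Y^{b_\mu}$. It is $\tau$-stable. At $\bar x$ the element $\gamma$ is conjugate into $a_\mu^jT(\CO_x)$, so its centralizer is a maximal torus $S$, split at $\bar x$. Choose $g_0\in G(F)$ with $g_0\tau(\gamma)g_0^{-1}=\gamma$. Then $\mathrm{Ad}(g_0)\tau$ descends $S$ to a torus over $K$, with $\gamma\in S(K)$. We again write $\tau$ for this action on $\Pi=S(F)\backslash S(\bA_F)$.

Let $\mathcal Y_\gamma\subset\mathcal Y$ be the part belonging to the class of $\gamma$. It embeds in $S(F)\backslash G(\bA_F)$, with $u=g^{-1}\gamma g$. The group $\Pi$ acts on it by left translation. This action preserves $u$, commutes with $U'$, and is compatible with $\tau$. The cocharacter $\mu_\gamma=g_{\bar x}\mu g_{\bar x}^{-1}$ of $S$ is independent of $g$, since $j\mu_\gamma$ is the valuation of $\gamma$ at $\bar x$. So right translation by $b_\mu$ acts on $\mathcal Y_\gamma$ as the single element $\eta\in\Pi$ given by $\mu_\gamma(\varpi_x)$ at $\bar x$. If $\eta=\tau(\zeta)\zeta^{-1}$ with $\zeta\in\Pi$, translation by $\zeta$ is the required bijection on this class.

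It remains to find $\zeta$. Let $K'$ be the splitting field of $S$, with group $\Gamma\subset W'$. Apply the product formula to the $K$-rational characters of $S$ at $\gamma$. Only $x$ and $v$ contribute, and the valuation of $\gamma$ at $v$ is bounded. So the $\Gamma$-average of $\mu_\gamma$ has norm $O(1/j)$ for a fixed $W'$-invariant norm, uniformly in $\gamma$. This average lies in $X_*(S)$, so it is zero for large $j$. Write $\mu_\gamma=|\Gamma|\mu'$ with $\mu'\in X_*(S)$. Then $\mu_\gamma=\sum_{\epsilon\in\Gamma}(\mu'-\epsilon\mu')$, so $\mu_\gamma$ is zero in the coinvariants $X_*(S)_\Gamma$.

Apply Lang's theorem to the generalized Jacobians of $K'$. The kernels are finite, so we may pass to the limit over the moduli. It follows that the degree identifies the cokernel of $\tau-1$ on the id\`ele classes of $K'\otimes_{\Fq}k$ with $\mathbb Z$. The corresponding cokernel for the torus $\Res_{K'/K}S$ is therefore $X_*(S)$. The norm to $S$ is $\Gamma$-invariant, so it induces a map
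\[
X_*(S)_\Gamma\to\Pi/(\tau-1)\Pi .
\]
Since $S$ splits at $\bar x$, this map sends $\mu_\gamma$ to the class of $\eta$. Hence $\eta\in(\tau-1)\Pi$.
\end{proof}

\subsection{The bound on degrees}

\begin{proof}[Proof of Proposition \ref{vanish}]
Let $\Sigma$ have multiplicity $n$ at $v$ and correspond to $U^{v,x}$ elsewhere. We use the notation of \S\ref{s:hecke}. The covering $\Ig_{\mu,\Sigma+nv}\to\Ig_{\mu,\Sigma}$ and the character $\psi\circ\beta$ define a rank one local system $\CL$, and
\[
e_nH^i(\mu)^{U^{v,x}}=H^i_c(\Ig_{\mu,\Sigma}\otimes k,\CL).
\]
Let $f:\Ig_{\mu,\Sigma}\to\CB$ be the projection. Its fiber at $E\in\CB(k)$ is the scheme $Y$ of modifications $\phi:{}^\tau\!E\dashrightarrow E$ of position $a_\mu$. Choose a lift $E^\natural\in\CB^\natural(k)$, and define $\beta_E:Y\to\Ga$ by $\phi({}^\tau\!E^\natural)=E^\natural+\beta_E(\phi)$. Raising the level of a shtuka means solving a Lang equation, so $\CL|_Y\cong\CL_\psi(\pm\beta_E)$.

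Put $a=\dim\operatorname{Aut}(E)=\dim\operatorname{Aut}({}^\tau\!E)$. Let $\CF$ be the $!$-direct image of $\CL_\psi^{\pm1}$ under the orbit map $\Ga\to\CB^\natural$ through ${}^\tau\!E^\natural$. For a map with fibers of dimension at most $a$, both $!$-direct image and $*$-pullback send $\pD^{\le0}$ into $\pD^{\le a}$ \cite[4.2.4]{BBD}. So $\CF$ is a Whittaker sheaf in $\pD^{\le a+1}$.

By base change, $R\Gamma_c(Y,\CL)[d(\mu)]$ is the stalk at $E^\natural$ of the convolution of $\CF$ with the extension by zero of $\Ql[d(\mu)]$ from one cell. Exchanging the roles of $E$ and ${}^\tau\!E$ replaces this cell by its inverse. We may therefore assume that the kernel is a Wakimoto sheaf. By Corollary \ref{amplitude} the convolution lies in $\pD^{\le a+1+C_1}$, so its stalk lies in degrees at most $2a+1+C_1$. Thus
\[
(f_!\CL)_E\in D^{\le d(\mu)+2a+1+C_1}.
\]

Choose a quasi-compact open substack of $\CB$ containing the image of $f$, and stratify it by the value of $a$. A stratum $S$ contributes to $H^i_c(\Ig_{\mu,\Sigma}\otimes k,\CL)$ only for
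\[
i\le d(\mu)+1+C_1+2(a+\dim S)\le d(\mu)+1+C_1+2C_2,
\]
by Lemma \ref{reduction}(3). Neither $C_1$ nor $C_2$ depends on $\mu$.
\end{proof}

\begin{thebibliography}{GHKR}

\bibitem[AcH]{AcH} P. Achar, A. Henderson, \emph{Geometric Satake, Springer correspondence, and small representations}, Selecta Math. 19 (2013).

\bibitem[ArH]{ArH} E. Arasteh Rad, U. Hartl, \emph{Uniformizing the moduli stacks of global $G$-shtukas}, Int. Math. Res. Not. (2021).

\bibitem[AB]{AB} S. Arkhipov, R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[CS]{CS} W. Casselman, J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).

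\bibitem[CH1]{CH1} D. Ciubotaru, M. Harris, \emph{On the generalized Ramanujan conjecture over function fields}, arXiv:2204.06053.

\bibitem[CH2]{CH2} D. Ciubotaru, M. Harris, \emph{On the generalized Ramanujan and Arthur conjectures over function fields}, arXiv:2311.15300.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[FR]{FR} J. F{\ae}rgeman, S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[Fl]{Fl} Y. Flicker, \emph{Regular trace formula and base change for $GL(n)$}, Ann. Inst. Fourier 40 (1990).

\bibitem[Fu1]{Fu1} K. Fujiwara, \emph{Theory of tubular neighborhood in \'etale topology}, Duke Math. J. 80 (1995).

\bibitem[Fu2]{Fu2} K. Fujiwara, \emph{Rigid geometry, Lefschetz--Verdier trace formula and Deligne's conjecture}, Invent. Math. 127 (1997).

\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).

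\bibitem[GLR]{GLR} D. Gaitsgory, V. Lafforgue, S. Raskin, \emph{The unramified Arthur--Ramanujan conjecture}, arXiv:2612.29494.

\bibitem[GL]{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[GHKR]{GHKR} U. G\"ortz, T. Haines, R. Kottwitz, D. Reuman, \emph{Affine Deligne--Lusztig varieties in affine flag varieties}, Compos. Math. 146 (2010).

\bibitem[Ha1]{Ha1} G. Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. 7 (1969).

\bibitem[Ha2]{Ha2} G. Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. 274/275 (1975).

\bibitem[KW]{KW} V. Kac, B. Weisfeiler, \emph{Coadjoint action of a semi-simple algebraic group and the center of the enveloping algebra in characteristic $p$}, Indag. Math. 38 (1976).

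\bibitem[KL]{KL} N. Katz, G. Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).

\bibitem[Laf02]{LLaf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Laf18]{VLaf} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Lo]{Lo} L. Lomel\'i, \emph{Functoriality for the classical groups over function fields}, Int. Math. Res. Not. (2009); \emph{Ramanujan Conjecture and Riemann Hypothesis for the unitary groups over function fields}, arXiv:2610.23985.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque 101--102 (1983).

\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

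\bibitem[NP]{NP} B. C. Ng\^o, P. Polo, \emph{R\'esolutions de Demazure affines et formule de Casselman--Shalika g\'eom\'etrique}, J. Algebraic Geom. 10 (2001).

\bibitem[O1]{O1} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Temperedness at ramified places for globally generic exceptional groups}, preprint, October 2026, github.com/openai/math.

\bibitem[Ro1]{Ro1} F. Rodier, \emph{Whittaker models for admissible representations of reductive $p$-adic split groups}, Proc. Sympos. Pure Math. 26 (1973).

\bibitem[Ro2]{Ro2} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466 (1975).

\bibitem[ST]{ST} W. Sawin, N. Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. 34 (2021).

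\bibitem[Sh]{Sh} F. Shahidi, \emph{Arthur packets and the Ramanujan conjecture}, Kyoto J. Math. 51 (2011).

\bibitem[Si]{Si} A. Silberger, \emph{Isogeny restrictions of irreducible admissible representations are finite direct sums of irreducible admissible representations}, Proc. Amer. Math. Soc. 73 (1979).

\bibitem[Su]{Su} S. Sun, \emph{Decomposition theorem for perverse sheaves on Artin stacks over finite fields}, Duke Math. J. 161 (2012).

\bibitem[Xu]{Xu} T. Xue, \emph{Nilpotent coadjoint orbits in small characteristic}, J. Algebra 397 (2014).

\end{thebibliography}

\end{document}
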